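\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amssymb,enumerate,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[The free boundary close to singularities]{A $C^2$ defining function for the free boundary of the obstacle problem, with optimal estimates close to singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the whole free boundary of the obstacle problem, singular points included, is the zero set of a $C^2$ function whose Hessian at a singular point is determined by the blow-up. Where the blow-up has rank at least two we find the optimal modulus of continuity of this Hessian. This gives a rate for the convergence of the cross sections of the coincidence set to ellipsoids. We also prove the conjecture of Eberle, Shahgholian and Weiss that paraboloids occur as blow-up limits with moving centers.
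\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An elastic membrane pressed against an obstacle is described by
\begin{equation}\label{eq:op}
\Delta u=c(x)\chi_{\{u>0\}},\quad u\ge0\quad\text{in }\Omega\subset\R^N,\qquad c>0\text{ locally Lipschitz},\quad N\geq 2.
\end{equation}
The object of interest is the \emph{coincidence set} $\cC=\{u=0\}$, together with the \emph{free boundary} $\Gamma=\Omega\cap\partial\{u>0\}$. By the work of Caffarelli \cite{C77,C98}, $\Gamma$ consists of regular points, near which it is a hypersurface, and of a closed set $\Sigma$ of singular points. The set $\Sigma$ has been studied in great detail \cite{M03,CSV,FS,FRS,FZ}. Much less is known about the way in which the regular part degenerates as it approaches $\Sigma$.

\subsection{The free boundary close to singularities}

Schaeffer's examples \cite{Sch} show that infinitely many components of $\cC$ may accumulate at a singular point, even for smooth $c$. Nevertheless Eberle, Shahgholian and Weiss \cite{ESW} proved, using the classification of global solutions \cite{ESWd,EFW}, that the cross sections of $\cC$ near a singular point are asymptotically ellipsoids. Their theorem describes each cross section in a ball of its own size, and the compactness proof gives no rate. The same is true of the analogue at infinity in \cite{ESWS}. They also conjectured that, for smooth $c$, paraboloids do arise as limits with moving centers.

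We describe $\cC$ at all scales by one function. Let $\cS$ be the set of positive semidefinite symmetric matrices of trace one. At $x^0\in\Sigma$,
\[
u_{x^0,r}(y):=\frac{u(x^0+ry)}{c(x^0)r^2}\to p(y)=\tfrac12\,y\cdot A(x^0)y\quad\text{as }r\to0,\qquad A(x^0)\in\cS .
\]
We put $n=\dim\ker A(x^0)$ and $m=N-n$. The map
\[
\cA(Q):=\frac12\int_0^\infty Q(I+tQ)^{-1}\det(I+tQ)^{-1/2}\,dt
\]
is a homeomorphism of $\cS$ that preserves kernels (Lemma \ref{lem:quad}). We set $Q(x^0):=\cA^{-1}(A(x^0))$ and
\[
\omega_m(r):=|\log r|^{-\frac2{m-2}}\quad(m\ge3),\qquad \omega_2(r):=e^{-\gamma\sqrt{|\log r|}}\quad(\gamma>0).
\]

\begin{mainthm}
Let $u$ solve \eqref{eq:op} with $c\in C^{1,\beta}_{\rm loc}(\Omega)$, $\beta\in(0,1)$. There is $F\in C^2(\Omega)$ such that:
\begin{enumerate}[(i)]
\item $\cC=\{F\le0\}$, $\ \Gamma=\{F=0\}$ and $\Sigma=\{F=0,\ \nabla F=0\}$.
\item $D^2F(x^0)=Q(x^0)$ for every $x^0\in\Sigma$.
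\item For every $x^0\in\Sigma$ with $m\ge2$ there are $C,\gamma,\delta>0$ such that
\[
\sup_{B_r(x^0)}|D^2F-Q(x^0)|+\sup_{B_1}|u_{x^0,r}-p|\le C\omega_m(r)\qquad\text{for }0<r<\delta .
\]
\end{enumerate}
Both bounds in (iii) are optimal:
\begin{enumerate}[(i)]\setcounter{enumi}{3}
\item For all $m\ge2$ and $n\ge1$ there are a solution with $c\equiv1$ and a singular point with these values of $m,n$ at which neither term in (iii) is $o(\omega_m(r))$, for any $F$ satisfying (i) and (ii). If $m=2$, this is meant for a sufficiently large $\gamma$.
\end{enumerate}
\end{mainthm}

Once $x^0\in\Sigma$ is fixed, $\omega$ denotes a modulus of continuity depending on $u$ and $x^0$, which may change from line to line. \emph{If $m\ge2$, it always has the form $C\omega_m$.} We write $x=(x',x'')\in\R^m\times\R^n$ with $\ker A(x^0)=\{x'=0\}$, and denote by $Q'$ the positive definite block of $Q(x^0)$. Up to dilation, $E':=\{\frac12x'\cdot Q'x'\le1\}$ is the ellipsoid of \cite{ESW}.

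\begin{cor}[Cross sections]\label{cor}
In the Main Theorem let $x^0=0$ and $n\ge1$. There are $\delta>0$ and functions $t'\in C^1$, $h\in C^2$, defined near $0\in\R^n$, with
\[
t'(0)=0,\quad h(0)=0,\quad \nabla h(0)=0,\qquad |Dt'(x'')|+|D^2h(x'')|\le\omega(|x''|),
\]
such that for small $|x''|$ the section $\cC(x'')=\{x'\in B'_\delta:u(x',x'')=0\}$ is as follows.
\begin{enumerate}[(a)]
\item If $h(x'')<0$, it is empty.
\item If $h(x'')=0$, it is the point $t'(x'')$, which is singular if and only if $\nabla h(x'')=0$.
\item If $h(x'')>0$, it is convex and contains no singular point. The boundary of $h^{-1/2}(\cC(x'')-t')$ is a normal graph over $\partial E'$ of $C^2$-norm at most $\omega(|x''|)$.
\end{enumerate}
\end{cor}

\begin{thm}[Lipschitz coefficients]\label{thm:lip}
Let $c$ be only locally Lipschitz and let $\beta\in(0,1)$. Then some $F\in C^{1,\beta}_{\rm loc}(\Omega)$ satisfies (i) and, near every $x^0\in\Sigma$,
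\[
|\nabla F(x)-Q(x^0)(x-x^0)|\le\omega(|x-x^0|)\,|x-x^0| .
\]
The bound for $u_{x^0,r}-p$ in (iii) remains true. Moreover, given $L\ge1$, for each regular point $x$ close to $x^0$ there are $r\in(0,|x-x^0|]$, a quadratic polynomial $P$ with $D^2P=Q(x^0)$ and $C^{-1}\le|\nabla P(0)|\le C$, and a function $f$, such that
\[
\{u_{x,r}=0\}\cap B_L=\{f\le0\},\qquad\|f-P\|_{C^{1,\beta}(B_L)}\le C_L\,\omega(|x-x^0|).
\]
\end{thm}

\begin{thm}[Paraboloids occur]\label{thm:par}
Let $A\in\cS$ have a nontrivial kernel and let $Q=\cA^{-1}(A)$. There are $c\in C^\infty$ and a solution of \eqref{eq:op} near the origin, with $0\in\Sigma$ and $A(0)=A$, such that the following holds. For every $b\in\R^N\setminus\{0\}$ there are regular points $x^k\to0$ and radii $r_k\to0$ for which $u_{x^k,r_k}$ converges to a global solution with coincidence set $\{\frac12y\cdot Qy+b\cdot y\le0\}$.
\end{thm}

For $b''\ne0$ this set is a paraboloid if $n=1$, and a cylinder over a paraboloid if $n>1$. Thus Theorem \ref{thm:par} proves the conjecture of \cite{ESW} in every dimension and for every blow-up with $n\geq1$.

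\begin{rem}[The coefficient]
Statements in $C^2$, including those in \cite{ESW}, require slightly more than a Lipschitz coefficient. Indeed $u=\frac12(x_2-x_1|x|)_+^2$ solves \eqref{eq:op} near $0\in\R^2$ with a Lipschitz $c$, and its free boundary $x_2=x_1|x_1|(1-x_1^2)^{-1/2}$ is not $C^2$.
\end{rem}

\begin{rem}[Earlier rates]
The convergence $u_{x^0,r}\to p$ was known with a rate $|\log r|^{-\eps}$, $\eps=\eps(N)>0$, by Colombo, Spolaor and Velichkov \cite{CSV}; see also \cite{FS}. Figalli and Serra \cite{FS} showed that a power rate can fail when $m\ge2$. The moduli $\omega_m$ are elliptic counterparts of extinction rates in the Stefan problem, for which see \cite{FRT,KW}.
\end{rem}

\begin{rem}[What is not proved]
For $m=1$, where the sections are intervals, we obtain $F\in C^2$ but no explicit modulus. For $m=2$ we do not identify the best $\gamma$. The example in (iv) has round sections, so it does not show that the bound in Corollary \ref{cor}(c) is optimal.
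\end{rem}

The main new tool is Lemma \ref{lem:mon}, an inequality of Monneau type for the difference of two solutions which holds at regular points. It replaces the singular point assumption of \cite{M03} by the vanishing of the affine part of the difference on one sphere.

\section{Notation and known results}

Balls in $\R^N,\R^m,\R^n$ are written $B_r,B'_r,B''_r$. We put $g_{[r]}(y):=r^{-2}g(ry)$, and $\|P\|:=\sup_{B_1}|P|$ for polynomials. A \emph{global solution} solves \eqref{eq:op} in $\R^N$ with $c\equiv1$. We fix $\beta\in(0,1)$ and treat two cases together: either $\ell=1$ and $\|\cdot\|_*$ is the Lipschitz norm, or $\ell=2$, $c\in C^{1,\beta}_{\rm loc}$ and $\|\cdot\|_*$ is the $C^{1,\beta}$-norm.

A \emph{defining function} for $u$ in an open set is a $C^1$ function that is positive in $\{u>0\}$, negative in the interior of $\cC$, zero on $\Gamma$, and has nonzero gradient at regular points. Gluing by a partition of unity preserves this property.

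Besides the facts recalled in the introduction we use the following; see \cite{C77,C98,Bl,M03,PSU}.

\begin{prop}\label{prop:known}
\begin{enumerate}[(a)]
\item Solutions are $C^{1,1}_{\rm loc}$. They are nondegenerate: $\sup_{B_r(x)}u\ge\frac{\inf c}{2N}r^2$ for $x\in\overline{\{u>0\}}$ and $B_r(x)\Subset\Omega$. If solutions with coefficients tending to $1$ converge locally uniformly, the limit is a solution and the coincidence sets converge locally in measure. The set $\Sigma$ has measure zero.
\item Let solutions $u_k$, with coefficients $\|c_k-1\|_*\to0$, converge uniformly to $U$ near a regular free boundary point of $U$. In a fixed neighborhood of that point and for large $k$, the free boundary of $u_k$ consists of regular points and is a graph, bounded in $C^{1,\alpha}$ uniformly in $k$ for some $\alpha>0$.
\end{enumerate}
\end{prop}

\begin{prop}[{\cite{EFW}}]\label{prop:EFW}
The coincidence set of a global solution is convex. If it has nonempty interior and is not $\R^N$, it is a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
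\end{prop}

\begin{prop}[{\cite[Lemma 3.1]{ESW}}]\label{prop:ESW}
Let $\Gamma\ni x^k\to x^0\in\Sigma$, $r_k\to0$ and $u_{x^k,r_k}\to U$. Then either $U=\frac12(y\cdot e)_+^2$ with $|e|=1$, or $U_{[r]}\to p$ as $r\to\infty$. If $|\{U=0\}|=0$, then $U=p$.
\end{prop}

As in \cite{ESW}, we measure the size of the geometry at $x\in\Gamma$ by
\[
\varrho(x):=\inf\{r>0:\ |\cC\cap B_r(x)|\le\tfrac14|B_r|\}.
\]
This function vanishes on $\Sigma$ and is bounded away from zero near each regular point.

\section{Main part}

\subsection{Global solutions and quadrics}

Let $\cP_\Lambda$ be the compact set of polynomials
\begin{equation}\label{eq:class}
P(y)=b\cdot(y-y_0)+\tfrac12(y-y_0)\cdot Q(y-y_0),\qquad Q\in\cS,\quad|b|,|y_0|\le\Lambda .
\end{equation}
It is invariant under $P\mapsto P_{[r]}$ for $r\ge1$. For such a $P$ we define
\[
P^t(y):=\min_z\Big\{P(z)+\frac{|y-z|^2}{2t}\Big\},\qquad J(t):=\det(I+tQ)^{-1/2},\qquad U_P:=\frac12\int_0^\infty(P^t)_+J\,dt .
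\]
For an ellipsoid the sets $\{P^t=0\}$ are the confocal ellipsoids, and this is a rewriting of the classical formula for its Newtonian potential. Put
\[
\sigma_m(\delta):=\int_0^\infty\min\{\delta,1/t\}(1+t)^{-m/2}dt.
\]
For small $\delta$ this is comparable to $\sqrt\delta$, $\delta|\log\delta|$ and $\delta$ when $m=1$, $m=2$ and $m\ge3$ respectively.

\begin{lem}\label{lem:quad}
Let $P,\tilde P\in\cP_\Lambda$, and let $Q_0\in\cS$ have rank $m$.
\begin{enumerate}[(a)]
\item $U_P$ is a global solution with coincidence set $\{P\le0\}$, and $(U_P)_{[r]}=U_{P_{[r]}}$. If $P=\frac12y\cdot Qy$, then $U_P=\frac12y\cdot\cA(Q)y$.
\item If both Hessians are close to $Q_0$, then $\sup_{B_L}|U_P-U_{\tilde P}|\le C(L,\Lambda,Q_0)\,\sigma_m(\|P-\tilde P\|)$. In particular $|(U_P)_{[r]}-\frac12y\cdot\cA(D^2P)y|\le Cr^{-1/2}$ in $B_1$ for $r\ge1$.
\item $\cA$ is a homeomorphism of $\cS$ that preserves kernels.
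\item If both Hessians equal $Q_0$, then $\|P-\tilde P\|\le C\sup_{B_L}|U_P-U_{\tilde P}|$, for some $C,L$ depending on $\Lambda,Q_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $\partial_tP^t=-\frac12|\nabla P^t|^2$, $D^2P^t=Q(I+tQ)^{-1}$ and $J'=-\frac12J\Delta P^t$. The last identity gives $\tr\cA(Q)=1$. The scaling property is immediate, and so is the case $\inf P=0$. If $\inf P<0$ and $P(y)>0$, then $t\mapsto P^t(y)$ has a unique zero $\lambda(y)$, and $\nabla\lambda=2\nabla P^\lambda/|\nabla P^\lambda|^2$. Hence
\[
\nabla U_P=\frac12\int_0^\lambda\nabla P^tJ\,dt,\qquad\Delta U_P=(1-J(\lambda))+J(\lambda)=1\qquad\text{in }\{P>0\}.
\]
Since $\lambda\to0$ at $\{P=0\}$, both $U_P$ and $\nabla U_P$ vanish there.

(b) Let $z$ be the minimizer in the definition of $P^t(y)$, so that $y-z=t\nabla P(z)=t\nabla P^t(y)$. If $P^t(y)\ge0$, convexity gives
\[
0=P(y_0)\ge P(z)+\tfrac1t(y-z)\cdot(y_0-z)\ge\tfrac1{2t}|y-z|^2-\tfrac1t|y-z||y-y_0|,
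\]
and therefore
\begin{equation}\label{eq:prox}
t|\nabla P^t(y)|=|y-z|\le2|y-y_0| .
\end{equation}
For $y\in B_L$ it follows that $(P^t(y))_+$ is unchanged if the minimum is restricted to $|z-y|\le2(L+\Lambda)$. (If $P^t(y)<0<P(y)$, use the minimizer at time $\lambda(y)$.) Also $P^t(y)\le|y-y_0|^2/(2t)$. With $\delta=\|P-\tilde P\|$ we obtain
\[
|(P^t)_+-(\tilde P^t)_+|\le C\min\{\delta,1/t\},\qquad(P^t)_+\le C/t .
\]
Finally $|J-\tilde J|\le C\min\{1,t\delta\}\max\{J,\tilde J\}$ and $J,\tilde J\le C(1+t)^{-m/2}$. This proves (b).

(c) Continuity follows from (b). The matrices $Q$ and $\cA(Q)$ have the same eigenspaces and the same kernel, because $q\mapsto\int\frac q{1+tq}J\,dt$ is strictly increasing. On diagonal matrices $\cA$ maps each face of the simplex into itself, so it is onto. Suppose $\cA(Q)=\cA(\tilde Q)$. The two matrices are then simultaneously diagonal, with the same kernel. The formula for $\cA$ is $0$-homogeneous, so we may multiply $\tilde Q$ by a constant and assume that $\tilde q_j\le q_j$ for all $j$ and $\tilde q_i=q_i>0$ for some $i$. Then $\tilde J\ge J$, and equality of the $i$-th eigenvalues of $\cA$ forces $\tilde J=J$. Hence $\tilde Q=Q$.

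(d) Let $\delta=\sup_{B_L}|U_P-U_{\tilde P}|$, where $L$ is large enough to contain the points used below. We may assume that $\delta$ is small. In an eigenbasis of $Q_0$,
\[
P^t(y)=\frac12\sum_{i\le m}\frac{q_i}{1+tq_i}(y_i-\tau_i)^2+v\cdot y''+a-\frac t2|v|^2,
\]
and likewise for $\tilde P$, with bounded parameters. The functions $U_P$ and $U_{\tilde P}$ are even in $y_i$ about $\tau_i$ and $\tilde\tau_i$ respectively. Reflecting twice,
\[
\big|U_{\tilde P}(se_i)-U_{\tilde P}\big((s+2\tilde\tau_i-2\tau_i)e_i\big)\big|\le2\delta .
\]
For large $s$ we have $\tilde P^1(se_i)>0$, and thus $\partial_iU_{\tilde P}(se_i)\ge C^{-1}$. So $|\tau-\tilde\tau|\le C\delta$. After a translation of $\tilde P$, which changes $\tilde P$ and $U_{\tilde P}$ by $O(\delta)$, we may assume that $\tau=\tilde\tau$. By symmetry we may also assume $|v|\le|\tilde v|$. Then $g:=P-\tilde P$ is an affine function of $y''$, and
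\[
g(y'')\le P^t-\tilde P^t\le g(y'')+t|\tilde v||\nabla g| .
\]
We evaluate at points where $|y'|$ is so large that $P^1,\tilde P^1>0$. If $g(y'')>0$, the left inequality gives $U_P-U_{\tilde P}\ge g(y'')/C$ at such a point. Consequently, for any fixed $K$,
\[
g(0)+K|\nabla g|\le C\delta .
\]
Now fix such a point with $y''=0$. By \eqref{eq:prox}, $t|\tilde v|\le C_0$ as long as $\tilde P^t\ge0$ there, with $C_0$ independent of $K$. If $\zeta:=-g(0)-C_0|\nabla g|$ is positive, then $P^t\le\tilde P^t-\zeta$ for these $t$, and $P^t<0$ afterwards. Thus $U_{\tilde P}-U_P\ge\zeta/C$, so in any case $\zeta\le C\delta$. Taking $K=C_0+1$ and adding the two inequalities gives $|\nabla g|\le C\delta$, and then $|g(0)|\le C\delta$.
\end{proof}

Near a nondegenerate quadric the free boundary depends on the solution in a Lipschitz way.

\begin{lem}\label{lem:reg}
Let $P_k\to P$ in $\cP_\Lambda$ with $\inf P<0$. Let $u_k$ be solutions in $B_{L+1}$ with coefficients $c_k$, and suppose that $\eps_k:=\sup|u_k-U_{P_k}|+\|c_k-1\|_*\to0$. For large $k$, $u_k$ has a defining function $f_k$ in $B_L$ with $\|f_k-P_k\|_{C^{\ell,\beta}(B_L)}\le C\eps_k$, where $C$ is independent of $k$.
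\end{lem}

\begin{proof}
Away from the smooth hypersurface $\{P=0\}$, nondegeneracy allows us to take $f_k=P_k$. By a partition of unity it remains to work near one point of $\{P=0\}$. There we choose coordinates $(\hat x,x_N)$ in which $\nabla P$ points in the direction $e_N$. By Proposition \ref{prop:known}(b), locally $\{u_k>0\}=\{x_N>g_k(\hat x)\}$. Boundary estimates for $\nabla u_k$ show that $u_k$ is uniformly $C^{2,\alpha}$ up to this graph, and so $\partial_{NN}u_k\ge\frac12$ above it in a fixed neighborhood.

Following \cite{KN}, let $v_k(\hat x,s):=\max_{x_N}(sx_N-u_k(\hat x,x_N))$ for small $s\ge0$, the maximum being taken over a fixed short interval. Then $v_k(\cdot,0)=0$, $g_k=\partial_sv_k(\cdot,0)$, and $v_k$ solves the uniformly elliptic equation
\[
\frac{1+|\nabla_{\hat x}\partial_sv_k|^2}{\partial_{ss}v_k}-\Delta_{\hat x}v_k=c_k(\hat x,\partial_sv_k).
\]
Schauder theory bounds $v_k$ in $C^{\ell+1,\beta}$. Let $V_k,G_k$ be the corresponding functions for $U_{P_k}$. By definition $|v_k-V_k|\le\eps_k$. The difference vanishes on $\{s=0\}$ and solves a linear elliptic equation whose coefficients are bounded in $C^{\ell-1,\beta}$ and whose right-hand side is $O(\eps_k)$ in $C^{\ell-1,\beta}$. Therefore $\|g_k-G_k\|_{C^{\ell,\beta}}\le C\eps_k$, and we take $f_k=P_k(\hat x,x_N-g_k+G_k)$.
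\end{proof}

\subsection{Blow-ups with moving centers}

From now on $x^0\in\Sigma$ is fixed and $Q_0=Q(x^0)$. We choose $M=M(N)$ such that a ball of radius $M$ with the origin on its boundary fills more than a third of $B_s$ for every $s\le2$.

\begin{lem}\label{lem:lim}
Let $\Gamma\ni x^k\to x^0$ and $0<r_k\to0$ with $r_k\ge\varrho(x^k)$. Along a subsequence, $u_{x^k,r_k}\to U_P$, where $P=\frac12y\cdot Q_0y+b\cdot y$ and $|b|<M$. Moreover $b=0$ if and only if $\varrho(x^k)/r_k\to0$.
\end{lem}

\begin{proof}
Let $U$ be a limit. Two global solutions with the same coincidence set of nonempty interior agree, since their difference is harmonic. By Propositions \ref{prop:EFW} and \ref{prop:ESW} and Lemma \ref{lem:quad}, $U$ is a half-space solution or $U=U_P$ with $P(0)=0$ and $\cA(D^2P)=A(x^0)$. In the latter case $P$ has the stated form, and $\{P\le0\}\supset B_{|b|}(-b)$ because $Q_0\le I$.

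Suppose that $U$ is a half-space solution or that $|b|\ge M$. By Proposition \ref{prop:known}, for large $k$ the set $\cC$ fills more than a quarter of $B_{sr_k}(x^k)$ for all $s\le2$. This contradicts $\varrho(x^k)\le r_k$. If $b\ne0$, the same argument for small $s$ bounds $\varrho(x^k)/r_k$ from below. If $b=0$, then $|\{U=0\}|=0$ and $\varrho(x^k)/r_k\to0$.
\end{proof}

Applying the lemma to singular $x^k$ and very small $r_k$, we see that $A$ and $Q$ are continuous on $\Sigma$. It also shows that for every $\eta>0$ there are $R_0,\delta>0$ such that
\begin{equation}\label{eq:thin}
\{u_{x,r}=0\}\cap B_1\subset\{|y'|\le\eta\}\qquad\text{if }x\in\Gamma\cap B_\delta(x^0),\quad R_0\varrho(x)\le r\le\delta,\quad r>0 .
\end{equation}

\subsection{The rate at the singular point}

\begin{prop}\label{prop:rate}
If $m\ge2$, then $\sup_{B_1}|u_{x^0,r}-p|\le C\omega_m(r)$ for small $r$.
\end{prop}

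\begin{proof}
If $n=0$, then $x^0$ is isolated in $\cC$ and $u$ is $C^{2,1/2}$ near $x^0$. So let $n\ge1$, and hence $N\ge3$. After rescaling we may assume that $x^0=0$, $c(0)=1$, $\overline{B_1}\subset\Omega$ and $\cC\cap B_1\subset\{|y'|^2\le|y|^2/(2N)\}$. Let $w=u-p$ and $\mu=-\Delta w=\chi_\cC+O(|y|)$. Put $r_j=2^{-j}$ and
\[
\theta_j:=\int_{\cC\cap(B_{r_j}\setminus B_{r_{j+1}})}\frac{dy}{|y|^N},\qquad
\Theta_j:=2^{-j/2}+\sum_{i\ge0}2^{-|i-j|}\theta_i,\qquad a_j:=\sum_{i\ge j}\theta_i,\qquad S_j:=\sum_{i\ge j}\Theta_i .
\]
Note that $\theta_j\to0$ and $\Theta_j\to0$.

\textbf{Step 1.} \emph{Expansion of $w$.}
Let $G=c_N|y|^{2-N}$ be the fundamental solution of $-\Delta$, and let $W_j=G*(\mu\chi_{B_{r_j}})$. The function
\[
h_j:=w-W_j=h_0+G*(\mu\chi_{B_1\setminus B_{r_j}})
\]
is harmonic in $B_{r_j}$. As $w(0)=|\nabla w(0)|=0$, its value and gradient at $0$ are those of $-W_j$. They are therefore $O(r_j^2\Theta_j)$ and $O(r_j\Theta_j)$. The second expression for $h_j$ gives $|D^3h_j|\le C\Theta_j/r_j$ in $B_{r_j/2}$. With $X_j:=D^2h_j(0)$ we get
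\begin{equation}\label{eq:exp}
w=W_j+\tfrac12y\cdot X_jy+O(r_j^2\Theta_j)\quad\text{in }B_{r_j/2},\qquad\|(W_j)_{[r_j]}\|_{L^1(B_1)}\le C\Theta_j .
\end{equation}
Since $w_{[r_j]}\to0$, we have $X_j\to0$. Hence $X_j=-\lim_{i\to\infty}\int_{B_{r_j}\setminus B_{r_i}}\mu\,D^2G$. Let $\tr''$ denote the trace over the variables $y''$. On $\cC\cap B_1$,
\[
\tr''D^2G=c_N(N-2)|y|^{-N}\big(N|y''|^2/|y|^2-n\big)\ge c_N|y|^{-N}.
\]
It follows that $a_j<\infty$ and
\begin{equation}\label{eq:X}
|X_j|\le C(a_j+r_j),\qquad\tr''X_j\le-c_Na_j+Cr_j .
\end{equation}
Exchanging the sums shows that $S_j$ is comparable to $a_j+\Theta_j$. By Kato's inequality $\Delta|w|\ge-C|y|$. So \eqref{eq:exp} and \eqref{eq:X} yield
\begin{equation}\label{eq:wS}
\sup_{B_{1/4}}|w_{[r_j]}|\le CS_j .
\end{equation}

\textbf{Step 2.} \emph{The constraint $u\ge0$.}
On $\{y'=0\}$ we have $w=u\ge0$. Averaging \eqref{eq:exp} over $\{0\}\times B''_{r_j/2}$ and using \eqref{eq:X}, we find
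\[
a_j\le C\Theta_j+C\int_{B_1\cap r_j^{-1}\cC}k(|y'|)\,dy,\qquad k(s)=\begin{cases}s^{2-m},&m\ge3,\\ \log(2/s),&m=2.\end{cases}
\]
The domain of integration has measure at most $C\Theta_j$. We split it at $|y'|=\Theta_j^{1/m}$. For large $j$ this gives $S_j\le C\Theta_j^{2/m}$ if $m\ge3$, and $S_j\le C\Theta_j|\log\Theta_j|$ if $m=2$. In other words,
\begin{equation}\label{eq:ode}
S_j-S_{j+1}=\Theta_j\ge C^{-1}\Phi(S_j),\qquad\Phi(S):=\begin{cases}S^{m/2},&m\ge3,\\ S/\log(e+1/S),&m=2.\end{cases}
\end{equation}
Thus $S_j^{1-m/2}$, respectively $(\log S_j)^2$, increases by at least a fixed amount at each step. So $S_j\le C\omega_m(r_j)$, and \eqref{eq:wS} concludes the proof.
\end{proof}

\subsection{A Monneau inequality for two solutions}

In this subsection $m\ge2$. A solution is \emph{thin at scale $r$} if its coincidence set in $B_r$ lies in $\{|y'|\le\eta r\}$, where $\eta=\eta(N,m)$ is fixed in the next proof. As in \cite{FS}, the point is that $\{y'=0\}$ has zero capacity.

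\begin{lem}\label{lem:mon}
Let $v$ and $U$ be solutions in $\overline{B_{\bar R}}$ with coefficients $c$ and $1$, where $|c(y)-1|\le\kappa|y|$. Suppose that both are thin at all scales in $[R,\bar R]$. Put $w=v-U$ and $H(r)=\|w_{[r]}\|_{L^2(\partial B_1)}$. Let $a(r)$ be the norm of the projection of $w_{[r]}$ onto the affine functions in $L^2(\partial B_1)$. Then
\[
\sup_{B_{1/2}}|w_{[r]}|\le C(N)\big(H(\bar R)+a(R)+\kappa\bar R\big)\qquad\text{for }R\le r\le\bar R .
\]
\end{lem}

\begin{proof}
We have $\Delta w=\mu+f$, where $\mu=\chi_{\{v>0\}}-\chi_{\{U>0\}}$, $w\mu\ge0$ and $|f|\le\kappa|y|$. In $B_1$ write $w_{[r]}=h_r+\xi_r$ with $h_r$ harmonic and $\xi_r\in H^1_0(B_1)$. Put $e(r)=\|\nabla\xi_r\|_{L^2(B_1)}$.

\textbf{Step 1.} \emph{Differential inequality.}
Expansion in spherical harmonics gives $\int_{B_1}|\nabla h_r|^2\ge2H^2-2a^2$. Also $\|w_{[r]}\|_{L^1(B_1)}\le C(H+e)$. Therefore
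\begin{equation}\label{eq:diff}
\frac r2(H^2)'=\int_{B_1}\big(|\nabla w_{[r]}|^2+w_{[r]}\Delta w_{[r]}\big)-2H^2\ge\frac12e^2-2a^2-C\kappa rH-C\kappa^2r^2 .
\end{equation}

\textbf{Step 2.} \emph{The affine part.}
Given $\eps>0$, there is $\eta>0$ such that every $\xi\in H_0^1(B_1)$ that is harmonic in $\{|y'|>\eta\}$ satisfies $\|\xi\|_{L^2(\partial B_s)}\le\eps\|\nabla\xi\|_{L^2}$ for all $s\in[\frac12,1]$. Indeed, take counterexamples of unit energy with $\eta\to0$. Any weak limit lies in $H^1_0(B_1)$ and is harmonic off a set of zero capacity, so it is zero. This contradicts the inequality $\|\xi\|^2_{L^2(\partial B_s)}\le C\|\xi\|_{L^2}\|\xi\|_{H^1}$.

Subtracting from $\xi_r$ the Green potential of $f(r\,\cdot)$, we deduce $\|\xi_r\|_{L^2(\partial B_s)}\le\eps e(r)+C\kappa r$. Now $w_{[sr]}=(h_r)_{[s]}+(\xi_r)_{[s]}$, and rescaling by $s$ multiplies the affine part of $h_r$ by at least $1/s$. Hence
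\[
a(r)\le s\,a(sr)+C(\eps e(r)+\kappa r),\qquad\tfrac12\le s\le1 .
\]
We take $s=\max\{\frac12,R/r\}$. In the norm of $L^2((R,\bar R),dr/r)$ we obtain, after absorbing $\frac12\|a\|$,
\begin{equation}\label{eq:aff}
\|a\|^2\le C_1\big(a(R)^2+\eps^2\|e\|^2+\kappa^2\bar R^2\big).
\end{equation}
We fix $\eps$, and with it $\eta$, so that $2C_1\eps^2\le\frac14$.

\textbf{Step 3.} \emph{Conclusion.}
Let $Z=H(\bar R)^2+a(R)^2+\kappa^2\bar R^2+\kappa\bar R\max_{[R,\bar R]}H$. Integrating \eqref{eq:diff} against $dr/r$ over $(R,\bar R)$ and using \eqref{eq:aff} gives $\|e\|^2\le CZ$, and then $\|a\|^2\le CZ$. Integrating over $(r,\bar R)$ instead gives $H(r)^2\le CZ$. By Young's inequality, $\max H\le C(H(\bar R)+a(R)+\kappa\bar R)$. The claim follows because $\Delta|w|\ge-\kappa|y|$.
\end{proof}

We now choose the comparison solution so that $a(R)=0$. A related matching of expansions is performed at infinity in \cite{ESWd,EFW}; here it takes place on a fixed sphere.

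\begin{lem}\label{lem:match}
Let $P=\frac12y\cdot Q_0y+b\cdot y$ with $b\ne0$. Let $v_k$ be solutions in $\overline{B_{\bar R_k}}$, $\bar R_k\to\infty$, with $|c_k-1|\le\kappa_k|y|$. Suppose that $v_k\to U_P$ locally uniformly and that, for some $R_0$, each $v_k$ is thin at all scales in $[R_0,\bar R_k]$. Then for large $k$ there are polynomials $P_k\to P$ with Hessian $Q_0$ such that
\[
L^{-2}\sup_{B_L}|v_k-U_{P_k}|\le C\Big(\sup_{B_1}|(v_k)_{[\bar R_k]}-p|+\bar R_k^{-1/2}+\kappa_k\bar R_k\Big),\qquad1\le L\le\bar R_k/2,
\]
with $C$ independent of $k$ and $L$.
\end{lem}

\begin{proof}
The polynomials with Hessian $Q_0$ form an affine space of dimension $N+1$. Let $\mathcal V$ be a small open neighborhood of $P$ in it. Each $\tilde P\in\mathcal V$ has a zero near the origin. There is $R\ge R_0$ such that all the $U_{\tilde P}$, $\tilde P\in\mathcal V$, are thin at all scales $r\ge R$.

Let $T(\tilde P)$ be the projection of $U_{\tilde P}$ onto the affine functions in $L^2(\partial B_R)$. The map $T$ is continuous. It is also injective. Indeed, if two polynomials have the same image, Lemma \ref{lem:mon} with $\kappa=0$ and $\bar R\to\infty$ shows that their solutions coincide, and Lemma \ref{lem:quad}(d) applies. By invariance of domain, $T$ is a homeomorphism onto an open set of affine functions. So for large $k$ the projection of $v_k$ equals $T(P_k)$, where $P_k\to P$. Apply Lemma \ref{lem:mon} with $a(R)=0$, and estimate $H(\bar R_k)$ by Lemma \ref{lem:quad}(b). The range $L\le R/2$ only costs a factor $R^2$.
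\end{proof}

\begin{lem}\label{lem:inv}
There is $C=C(Q_0)$ such that $|Q-Q_0|\le C|\cA(Q)-\cA(Q_0)|$ for all $Q\in\cS$.
\end{lem}

\begin{proof}
Otherwise there are $Q_k\to Q_0$ with $0<\delta_k:=|\cA(Q_k)-\cA(Q_0)|=o(|Q_k-Q_0|)$. Fix $b\ne0$, let $P$ be as in Lemma \ref{lem:match}, and put $\tilde P_k=\frac12y\cdot Q_ky+b\cdot y$. For large $k$, $v_k=U_{\tilde P_k}$ is thin at all scales above a fixed one. Lemma \ref{lem:match}, with $\bar R_k$ sufficiently large, gives $\sup_{B_2}|v_k-U_{P_k}|\le C\delta_k$. By Lemma \ref{lem:reg}, $|P_k-\tilde P_k|\le C\delta_k$ on $\{\tilde P_k=0\}\cap B_1$.

So a subsequence of $(P_k-\tilde P_k)/\|P_k-\tilde P_k\|$ converges to a nonzero harmonic polynomial of degree at most two that vanishes on $\{P=0\}\cap B_1$. As $m\ge2$ and $b\ne0$, $P$ is irreducible and changes sign in $B_1$. The limit is therefore a multiple of $P$, which is impossible because $\Delta P=1$.
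\end{proof}

\subsection{Approximation at every point and scale}

We allow again all $m\ge1$. For $x\in\Gamma$ and $0<r\leq1$ with $B_{\sqrt r}(x)\Subset\Omega$, put
\[
\cE(x,r,P):=r+\sup_{1\le L\le r^{-1/2}}L^{-3}\sup_{B_L}|u_{x,r}-U_P| .
\]

\begin{prop}\label{prop:approx}
Let $x\in\Gamma$ and $r>0$ with $r\ge\varrho(x)$, and let $d:=|x-x^0|+r$ be small. There is $P\in\cP_M$ with Hessian $Q_0$ such that $\cE(x,r,P)\le\omega(d)$. If $x\in\Sigma$, then also $|Q(x)-Q_0|\le\omega(|x-x^0|)$.
\end{prop}

\begin{proof}
For $m=1$ this follows from Lemma \ref{lem:lim}, the uniform quadratic growth of $u_{x,r}$ and the continuity of $Q$. Let $m\ge2$ and put $\bar r=2\sqrt d$. By Proposition \ref{prop:rate}, after decreasing $\gamma$ if $m=2$,
\begin{equation}\label{eq:outer}
\sup_{B_1}|u_{x,\bar r}-p|\le C\omega_m(2\bar r)+C\sqrt d\le C\omega_m(d).
\end{equation}

Suppose first that $x\in\Sigma$. By \eqref{eq:thin}, Lemma \ref{lem:mon} applies to $u_{x,1}$ and $p$ on $[R,\bar r]$ for every small $R>0$. As $R\to0$, $w_{[R]}$ tends to a homogeneous harmonic polynomial of degree two, so $a(R)\to0$. Hence $\sup_{B_{1/2}}|u_{x,s}-p|\le C\omega_m(d)$ for all $s\le\bar r$. This proves the first claim with $P=\frac12y\cdot Q_0y$. Letting $s\to0$ gives $|A(x)-A(x^0)|\le C\omega_m(d)$, and Lemma \ref{lem:inv} proves the second.

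For regular points it is enough to show that every sequence $(x^k,r_k)$ with $d_k\to0$ has a subsequence along which the bound holds with a fixed constant. Let $\varrho_k=\varrho(x^k)\le r_k$. By Lemma \ref{lem:lim} we may assume that $v_k=u_{x^k,\varrho_k}\to U_P$ with $0<|b|<M$. By \eqref{eq:thin}, Lemma \ref{lem:match} applies with $\kappa_k=C\varrho_k$ and $\bar R_k=\bar r_k/\varrho_k\ge d_k^{-1/2}$. By \eqref{eq:outer}, its right-hand side is at most $C\omega_m(d_k)$. For large $k$ we have $P_k\in\cP_M$, and $(P_k)_{[r_k/\varrho_k]}$ is the required polynomial.
\end{proof}

\subsection{Construction of the defining function}

\begin{proof}[Proof of the Main Theorem (i)--(iii) and of Theorem \ref{thm:lip}]
We may assume $\Sigma\ne\emptyset$. The bound for $u_{x^0,r}-p$ is Proposition \ref{prop:rate}.

\textbf{Step 1.} \emph{Definition of $F$.}
The function
\[
s(z):=\min\Big\{1,\ \dist(z,\partial\Omega),\ \inf_{x\in\Gamma}\big(\varrho(x)+|z-x|\big)\Big\}
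\]
is $1$-Lipschitz, vanishes exactly on $\Sigma$, and satisfies $s\le\dist(\cdot,\Sigma)$. Take a Whitney cover of $\Omega\setminus\Sigma$ by balls $D_j=B_{s_j/8}(z_j)$, $s_j=s(z_j)$, with bounded overlap. Take a subordinate partition of unity with $|D^i\varphi_j|\le C_is_j^{-i}$. Intersecting balls have comparable radii. Put $r_j=2s_j$, and let $\|g\|_j$ be the $C^{\ell,\beta}$-norm of $r_j^{-2}g(z_j+r_j\,\cdot)$ in $B_{1/16}$.

Call $j$ \emph{close} if $r_j\le1$ and there is $x_j\in\Gamma$ with $\varrho(x_j)+|z_j-x_j|\le r_j$ and $B_{\sqrt{r_j}}(x_j)\Subset\Omega$. Every $j$ with $z_j$ near enough to a given singular point is close. For close $j$ choose $y_j\in\Sigma$ with $|y_j-z_j|\le2\dist(z_j,\Sigma)$. Let $P_j$ minimize $\cE(x_j,r_j,\cdot)$ among the elements of $\cP_M$ with Hessian $Q(y_j)$, and call the minimum $\cE_j$. Put $\hat P_j(x)=r_j^2P_j((x-x_j)/r_j)$. For all other $j$ put $\hat P_j=0$.

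Defining functions of class $C^{\ell,\beta}$ exist in $D_j$, because $\overline{D_j}\cap\Sigma=\emptyset$. Choose one, $f_j$, for which $\|f_j-\hat P_j\|_j$ exceeds its infimum by at most $r_j$. We set
\[
F:=\sum_j\varphi_jf_j,\qquad\tilde F:=\sum_j\varphi_j\hat P_j\quad\text{in }\Omega\setminus\Sigma,\qquad F=\tilde F=0\quad\text{on }\Sigma .
\]
Then $F$ is a defining function in $\Omega\setminus\Sigma$. The construction does not depend on a choice of singular point.

We now fix $x^0\in\Sigma$, consider $z_j$ near $x^0$, and abbreviate $\omega(|z_j-x^0|)$ by $\omega$. Note that $|x_j-x^0|+|y_j-x^0|+r_j\le C|z_j-x^0|$.

\textbf{Step 2.} \emph{Neighboring polynomials are close.}
By Proposition \ref{prop:approx}, $|Q(y_j)-Q_0|\le\omega$. Exchanging these two matrices in \eqref{eq:class} keeps a polynomial in $\cP_M$. By Lemma \ref{lem:quad}(b), applied to $P_{[L]}$, the exchange alters $\cE$ by at most $C\sigma_m(\omega)$, which is again a modulus of the type $\omega$. Hence Proposition \ref{prop:approx} gives $\cE_j\le\omega$.

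Let $D_i\cap D_j\ne\emptyset$. Replace the Hessians of $P_i$ and $P_j$ by $Q_0$, and express both in the variable $(x-x_j)/r_j$. They then lie in $\cP_\Lambda$ with $\Lambda=\Lambda(N)$. Since $c(x_i)/c(x_j)=1+O(r_j)$, both of their solutions are within $C_L\omega$ of $u_{x_j,r_j}$ in each fixed ball $B_L$. By Lemma \ref{lem:quad}(d),
\begin{equation}\label{eq:overlap}
\|\hat P_i-\hat P_j\|_j\le\omega .
\end{equation}

\textbf{Step 3.} \emph{We claim that $\|f_j-\hat P_j\|_j\le C\cE_j$.}
If not, the ratio tends to infinity along a sequence with $z_j\to x^0$ and $P_j\to P$. Then $u_{x_j,r_j}\to U_P$. If $\inf P<0$, this contradicts Lemma \ref{lem:reg}.

Let $\inf P=0$, so that the rescaled coincidence sets tend to zero in measure. A point $x\in\Gamma\cap2D_j$ would satisfy $\varrho(x)\ge s(x)\ge\frac34s_j$, so $\cC$ would fill a quarter of $B_{s_j/2}(x)$. Thus, for large $j$, $2D_j$ misses $\Gamma$, and $u>0$ in $2D_j$. Suppose that $P_j(y)=-\sigma<0$ at a point $y$ of the rescaled ball $D_j$. Necessarily $\sigma\to0$. As $D^2P_j\le I$, the set $\{P_j\le0\}$ contains the closed ball with center $y-\nabla P_j(y)$ and radius $(|\nabla P_j(y)|^2+2\sigma)^{1/2}$. It therefore contains a closed ball of radius $\sqrt{2\sigma}$ containing $y$. In that ball $0<u_{x_j,r_j}\le C\cE_j$, so nondegeneracy gives $\sigma\le C\cE_j$. Consequently $\hat P_j+C\cE_jr_j^2$ is positive in $D_j$ for a large fixed $C$. It is then a defining function there, and we have a contradiction.

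\textbf{Step 4.} \emph{Regularity across $\Sigma$.}
In $D_j$ we have $F-\hat P_j=\sum_i\varphi_i(f_i-\hat P_j)$, and similarly for $\tilde F$. Put $F^*=F$ if $\ell=2$, and $F^*=\tilde F$ if $\ell=1$. Steps 2 and 3 give $\|F-\hat P_j\|_j\le\omega$ and, for $x\notin\Sigma$ near $x^0$,
\[
|F|+|F^*|\le Cs^2,\qquad|\nabla F|+|\nabla F^*|\le Cs,\qquad|\nabla F-\nabla F^*|\le\omega s,\qquad|D^2F^*-Q_0|\le\omega ,
\]
where now $\omega=\omega(|x-x^0|)$. Thus $F$ and $F^*$ are $C^1$ with zero gradient on $\Sigma$, which proves (i). Moreover $\nabla F$ is locally $C^\beta$ and $\nabla F^*$ is locally Lipschitz. The matrix field equal to $D^2F^*$ off $\Sigma$ and to $Q$ on $\Sigma$ is continuous, since $x^0$ was arbitrary. As $|\Sigma|=0$, it is the weak derivative of $\nabla F^*$. Hence $F^*\in C^2(\Omega)$, and together with Proposition \ref{prop:approx} we obtain (ii), (iii) and the first estimate in Theorem \ref{thm:lip}.

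Finally, let $x$ be a regular point near $x^0$. The function $u_{x,|x-x^0|}$ is close to a translate of $p$, so $\varrho(x)\le|x-x^0|$. Apply Proposition \ref{prop:approx} with $r=\varrho(x)$. By Lemmas \ref{lem:lim} and \ref{lem:quad}(d), every limit of the resulting polynomials as $x\to x^0$ vanishes at the origin and has nonzero gradient there. The last assertion of Theorem \ref{thm:lip} now follows from Lemma \ref{lem:reg}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Near the origin $F$ is uniformly convex in $x'$. The implicit function theorem gives $t'\in C^1$ with $\nabla'F(t'(x''),x'')=0$. Put $h(x'')=-F(t'(x''),x'')$. Then $\nabla h=-\nabla''F(t'(\cdot),\cdot)$ is $C^1$. The bounds for $Dt'$ and $D^2h$ hold because $Q(0)$ vanishes outside the block $Q'$. Parts (a) and (b) follow from (i).

If $h>0$, then $\nabla'F\neq0$ on the boundary of the section, so that boundary is regular. The convex function $y'\mapsto h^{-1}F(t'+\sqrt h\,y',x'')$ equals $-1$ and has zero gradient at the origin. Since $|t'|+\sqrt h\le C|x''|$, its Hessian is within $\omega(|x''|)$ of $Q'$ on $2E'$. It is therefore $\omega(|x''|)$-close to $\frac12y'\cdot Q'y'-1$ in $C^2(2E')$, which gives (c).
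\end{proof}

\subsection{Examples}

\begin{proof}[Proof of the Main Theorem (iv)]
Adding dummy variables, we may assume $n=1$ and $N=m+1$. For a solution with $0\in\Sigma$ let
\[
\vartheta(r):=\sup\{|x'|^2/|x|^2:\ x\in\cC,\ 0<|x|\le r\}.
\]
On $\cC$ we have $u=0$ and $F\le0$. So if either term in (iii) is $o(\omega_m)$, then $\vartheta=o(\omega_m)$. We construct a solution for which this fails. Step 1 adapts the anomalous points of \cite{FS}.

\textbf{Step 1.} \emph{Convergence slower than any power.}
Let $u^\tau$ be the solution with $c\equiv1$ in $B_1'\times(-1,1)$ and boundary values $\tau\cos(\pi x_N/2)$, $\tau\ge0$. It is continuous in $\tau$, and $u^\tau(0)>0$ for large $\tau$. Let $u=u^\tau$ for the largest $\tau$ with $u^\tau(0)=0$. By nondegeneracy and maximality, $0\in\Gamma$. The solution is radial in $x'$ and even in $x_N$, so $0\in\Sigma$.

Comparing $u$ with its reflection across $\{x_N=\lambda\}$, $0<\lambda<1$, shows that $v:=-\partial_Nu\ge0$ for $x_N>0$. Hence $p=|x'|^2/(2m)$. For each $\alpha\in(0,1)$, $v$ is harmonic near the origin in the connected cone $K_\alpha=\{x_N>0,\ |x'|>\alpha|x|\}$. It is positive there. Otherwise it would vanish in a component of $\{u>0,\ x_N>0\}$, and $u$ would be a positive constant on a vertical segment reaching $\{x_N=1\}$, where $u=0$.

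A point has zero capacity in $S^m$. So the positive homogeneous harmonic function in $K_\alpha$ with zero boundary values has degree tending to $1$ as $\alpha\to0$. On a small sphere, $v$ dominates a multiple of this function, by positivity in $K_{\alpha/2}$ and Hopf's lemma on $\{x_N=0\}$. The maximum principle gives $v\ge c_\eps|x|^{1+\eps}$ on $\{|x'|=x_N\}$ near $0$, for every $\eps>0$. Near this set $w=u-p$ is harmonic and $v=-\partial_Nw$. We use the notation of Proposition \ref{prop:rate}. By interior gradient estimates and \eqref{eq:wS},
\begin{equation}\label{eq:slow}
2^{\eps j}S_j\to\infty\qquad\text{for every }\eps>0 .
\end{equation}

\textbf{Step 2.} \emph{Reversing \eqref{eq:ode}.}
By \eqref{eq:wS}, $r_j^{-1}\cC\cap B_{1/4}\subset\{|y'|\le\lambda_j\}$ with $\lambda_j=C\sqrt{S_j}$. We claim that $\theta_{j+3}\le C\Phi(S_j)$ for large $j$. For $m\ge3$ this is immediate. For $m=2$, test $-\Delta w_{[r_j]}=\chi_{r_j^{-1}\cC}$ with $\zeta(y)\min\{1,\log|y'|/\log\lambda_j\}$, where $0\le\zeta\in C_c^\infty(B_{1/4})$ equals $1$ on $B_{1/8}$. The Laplacian of this test function has mass at most $C/|\log\lambda_j|$, and the claim follows from \eqref{eq:wS}.

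Let $\eps=1/(4m)$. Call $j$ a \emph{record} if $2^{\eps i}S_i\le2^{\eps j}S_j$ for all $i\le j$. By \eqref{eq:slow} there are arbitrarily large records. The function $\Phi$ is increasing and $\Phi(\lambda S)\le\lambda^m\Phi(S)$ for $\lambda\ge1$. At a record we therefore have $\theta_i\le C2^{|i-j|/4}\Phi(S_j)$ for all $i$ beyond a fixed index. Also $2^{-j/2}\le C\Phi(S_j)$ by \eqref{eq:slow}. Hence
\[
S_j-S_{j+1}=\Theta_j\le C\Phi(S_j).
\]
Since $\Phi(S)=o(S)$, the successor of a large record is again a record. So this inequality holds for all large $j$. It gives $S_j\ge C^{-1}j^{-2/(m-2)}$ if $m\ge3$, and $S_j\ge e^{-C\sqrt j}$ if $m=2$.

\textbf{Step 3.} \emph{Conclusion.}
We have $\theta_j\le C\vartheta(r_j)^{m/2}$ and $S_j\le C(a_j+\Theta_j)$. If $m\ge3$ and $\vartheta=o(\omega_m)$, then $\theta_j=o(j^{-m/(m-2)})$, and so $S_j=o(j^{-2/(m-2)})$. If $m=2$ and $\vartheta=O(\omega_2)$, then $S_j=O(e^{-\gamma\sqrt j/2})$. Both conclusions contradict Step 2, the second one when $\gamma$ is large.
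\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:par}]
In the spirit of \cite{Sch}, we let small components accumulate at the origin. Let $p=\frac12x\cdot Ax$, let $e\in\ker A$ be a unit vector, and put $z^k=4^{-k}e$. The balls $D_k=B_{4^{-k}/2}(z^k)$ are disjoint. Choose cutoffs $\zeta_k\in C_c^\infty(D_k)$ with values in $[0,1]$, equal to $1$ on $\frac12D_k$, and with $|D^i\zeta_k|\le C_i4^{ki}$. Let
\[
P_k=\tfrac12(x-z^k)\cdot Q_k(x-z^k)-\eps_k,\qquad E_k=\{P_k\le0\},
\]
with $Q_k\in\cS$ positive definite and $0<\eps_k\le4^{-4k}$. Note that $p(\cdot-z^k)=p$. We use Lemma \ref{lem:quad}(b) and interior estimates for harmonic functions. Choosing first $Q_k$ close to $Q$ and then $\eps_k$ small, we can arrange that $Q_k\to Q$, $E_k\subset\frac18D_k$ and
\[
\|U_{P_k}-p\|_{L^\infty(D_k)}+\|U_{P_k}-p\|_{C^k(D_k\setminus\frac14D_k)}\le4^{-k^2}.
\]
Define
\[
u:=\Big(1-\sum_k\zeta_k\Big)\big(p+e^{-1/|x|^2}\big)+\sum_k\zeta_kU_{P_k}.
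\]
Then $u\ge0$ and $\{u=0\}=\{0\}\cup\bigcup_kE_k$. Put $c=1$ on $\{0\}\cup\bigcup_k\frac12D_k$, and $c=\Delta u$ elsewhere. The function $c$ is smooth away from the origin. The functions $u-p$, $c-1$ and all derivatives of $c$ decay faster than any power of $|x|$. Hence $c$ is smooth and positive near $0$, $u$ solves \eqref{eq:op} there, and $0$ is a singular point with blow-up $p$.

Given $b\ne0$, let $x^k\in\partial E_k$ be the point with outer normal $b/|b|$, and let $r_k=|\nabla P_k(x^k)|/|b|$. Then $r_k\le\sqrt{2\eps_k}/|b|=o(4^{-k})$. On balls exhausting $\R^N$, $u_{x^k,r_k}$ coincides with the solution associated with $\frac12y\cdot Q_ky+b\cdot y$. By Lemma \ref{lem:quad}(b) it converges to the solution associated with $\frac12y\cdot Qy+b\cdot y$.
\end{proof}

\end{document}
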